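\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=28truemm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\C{{\mathbb C}}\def\A{{\mathbb A}}
\def\F{{\mathbb F}}\def\TT{{\mathbb T}}\def\cO{{\mathcal O}}\def\cD{{\mathcal D}}
\def\cL{{\mathscr L}}\def\cH{{\mathscr H}}\def\e{\varepsilon}\def\one{{\bf 1}}
\def\GL{{\bf GL}}\def\Sp{{\bf Sp}}\def\Mp{{\bf Mp}}\def\SO{{\bf SO}}
\def\tpi{\widetilde\pi}\def\bH{{\bf H}}

\title[Quadratic twists of spinor $L$-functions]{Non-vanishing of quadratic twists of spinor $L$-functions for Siegel cusp forms of level one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be any cuspidal Siegel eigenform of degree two, level one and even weight which is not a Saito--Kurokawa lift. We prove that a positive proportion of the quadratic twists of its spinor $L$-function are non-zero at the centre. In fact there are two explicit sets of discriminants of positive lower density, independent of $F$, such that the central value is non-zero on the whole of one of them. We also show that $L(\frac12,F)$ and $L(\frac12,F,\chi_{-8})$ never vanish together.
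\end{abstract}
\maketitle

\section{Introduction}
Central values of quadratic twists of the spinor $L$-function govern the special Bessel periods of a Siegel cusp form of degree two, by B\"ocherer's conjecture, now a theorem of Furusawa and Morimoto \cite{FM}. Their non-vanishing has mostly been studied by averaging over the form (\cite{Bl}, \cite{Wa}, \cite{BD}). Kuga and Tsuzuki \cite{KT}, whose paper is our starting point, use a relative trace formula to find, in each large even weight, a form of level one with three non-zero central values and with Satake parameters in a prescribed set. Such averages give no information about a given form.

For a given form one expects, following Goldfeld, that almost all quadratic twists of root number $+1$ are non-zero at the centre. For elliptic curves this has recently been proved in \cite{OA}. On $\GL_2$ and $\GL_3$, non-vanishing twists can be found from the first moment (\cite{FH}, \cite{BFH}). On $\GL_4$, Radziwi\l\l\ and Yang \cite{RY} obtained non-vanishing twists by Dirichlet characters of unrestricted order. For quadratic characters the existence of even one non-vanishing twist is a known difficulty; see the introduction of \cite{GI}. We know of no result in the literature that provides one for an arbitrary Siegel eigenform of level one. In this paper we obtain a positive proportion of them, for every such form of even weight.

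\subsection{Main results}
Groups are indexed by the size of their matrices. Let $k\geq4$ and $j\geq0$ be even, and let $\mathcal B_{k,j}$ be the set of cuspidal Hecke eigenforms of weight $\det^k\otimes{\rm Sym}^j$ on $\Sp_4(\Z)$ which are not Saito--Kurokawa lifts. The case $j=0$ is that of scalar weight $k$. Throughout, $d$ is a fundamental discriminant or $1$, $\chi_d$ is its Kronecker character and $h(d)$ its class number. The twisted spinor $L$-function $L(s,F,\chi_d)$ is normalized to have centre $\frac12$. Its root number is $(-1)^k$ for every $d$, which is why $k$ must be even.

\begin{thm}\label{T1}
For every $F\in\mathcal B_{k,j}$,
$$\liminf_{X\to\infty}\frac{\#\{|d|\leq X\mid L(\tfrac12,F,\chi_d)\neq0\}}{\#\{|d|\leq X\}}\geq\frac3{32}.$$
\end{thm}

The twists are explicit. Set
\begin{align*}
\cD^+&:=\{d>0\mid d\equiv2\ ({\rm mod}\ 3),\ 3\nmid h(-3d)\}=\{5,8,17,41,\dots\},\\
\cD^-&:=\{d<0\mid d\equiv2\ ({\rm mod}\ 3),\ 3\nmid h(d)\}=\{-4,-7,-19,-40,\dots\}.
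\end{align*}
For $d<0$ with $d\equiv1\pmod 3$, write $(3)=\mathfrak p\bar{\mathfrak p}$ and $\mathfrak p^{h(d)}=(\alpha)$ in $\Q(\sqrt d)$. Let $\cD^0$ be the set of such $d$ with $3\nmid h(d)$ and $\bar\alpha^2\not\equiv1\pmod{\mathfrak p^2}$. It contains $-8$ and $-11$.

\begin{thm}\label{T2}
Let $F\in\mathcal B_{k,j}$.
\begin{itemize}
\item[(i)] Either $L(\frac12,F,\chi_d)\neq0$ for all $d\in\cD^+$, or $L(\frac12,F,\chi_d)\neq0$ for all $d\in\cD^-$.
\item[(ii)] Either $L(\frac12,F)\neq0$, or $L(\frac12,F,\chi_d)\neq0$ for all $d\in\cD^0$.
\end{itemize}
In each part the alternative can be chosen so that the $3$-adic Bloch--Kato Selmer groups of all the twists in it vanish as well.
\end{thm}

The alternatives are not exclusive. The proof does not say which of them holds, so it does not show that $L(\frac12,F)\ne0$ for every $F$. Like \cite{KT}, we use Arthur's endoscopic classification \cite{Ar}; we also use its extensions \cite{Ta}, \cite{GI}, \cite{Li}. These rest on the twisted weighted fundamental lemma, whose status is described in the introduction of \cite{Li}. There is no other hypothesis.

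The idea is as follows. The $3$-adic Galois representation $V$ of $F$ is always Eisenstein modulo $3$. As a result, the global cohomology groups of a twist from $\cD^+$ and of a twist from $\cD^-$ are complementary Lagrangian planes in one four-dimensional local cohomology group. The Bloch--Kato condition is a third Lagrangian plane, and by parity it meets each of the first two in dimension $0$ or $2$. It cannot equal both. To pass to $L$-values, we show that a vanishing central value produces a Selmer class.

Congruences modulo $3$ were combined with the Davenport--Heilbronn theorem on $\GL_2$ by Vatsal \cite{Va} and Kriz--Li \cite{KL}, among others. Our construction of a Selmer class follows Ribet's method as developed by Skinner--Urban \cite{SU}, Bella\"iche--Chenevier \cite{BC1} and Hernandez \cite{He} on unitary groups. A unitary group sees the product of a positive and a negative twist, which is useless here, so we work on a metaplectic group. The parity results of Nekov\'a\v r \cite{Ne} and Pottharst--Xiao \cite{PX} compare members of a family with a Panchishkin condition. We need instead a comparison with the reduction modulo $3$. It is modelled on Nakamura's $\e$-isomorphisms \cite{Na}; in rank two see \cite{BKNO}.

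\subsection{Structure of paper}
Notation is fixed in \S2. In \S3 we determine $V$ modulo $3$, and in \S4 we decompose its local cohomology. In \S5 we state the two propositions on Selmer groups that we need and deduce Theorems \ref{T1} and \ref{T2}. Two consequences are given in \S6. The first proposition is proved in \S\S7--9 and the second in \S10.

\section{Preliminaries}
Let $p$ be an odd prime; $p=3$ except in Proposition \ref{Pconv} and \S\S7--9. Fix an isomorphism $\overline\Q_p\cong\C$, and let $|\cdot|_\infty$ be the complex absolute value. Let $L$ be a finite extension of $\Q_p$, enlarged when necessary, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. Let $\e$ be the cyclotomic character and $\omega$ its reduction. Frobenius elements are geometric, and $\e$ has Hodge--Tate weight $-1$.

\subsection{Galois representations}\label{sGal}
Let $\mu$ be a self-dual cuspidal representation of $\GL_n(\A)$. Let $c\in\frac12\Z$ be such that the infinitesimal character of $\mu|\cdot|^c$ consists of distinct integers. By \cite{CH} and \cite{Ca}, $\mu$ is tempered at all primes and there is a semisimple $p$-adic representation $\rho(\mu|\cdot|^c)$ of $G_\Q$ matching $\mu|\cdot|^c$ at every prime under the local Langlands correspondence. Its Hodge--Tate weights are the negatives of those integers, and it is crystalline if $\mu_p$ is unramified.

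A form $F\in\mathcal B_{k,j}$ transfers to an everywhere unramified cuspidal representation $\Pi$ of $\GL_4(\A)$ of symplectic type (\cite{Ar}, \cite[\S9.1]{CL}). Its infinitesimal character is $\{\pm(\frac j2+k-\frac32),\pm\frac{j+1}2\}$. Put $V:=\rho(\Pi|\cdot|^{1/2})$ and $V_d:=V\otimes\chi_d$, where $p\nmid d$. Then:
\begin{itemize}
\item $V_d$ has a perfect alternating pairing with values in $L(1)$, by \cite{BC2};
\item $V_d$ is crystalline, with Hodge--Tate weights $h$ and $-1-h$ for $h\in\{\frac j2,\frac j2+k-2\}$;
\item at every prime $\ell$, including $p$, the Frobenius eigenvalues have complex absolute value $\ell^{-1/2}$.
\end{itemize}
Hence $H^1(\Q_\ell,V_d)=0$ for $\ell\neq p$, and $H^1(\Q_p,V_d)$ is a four-dimensional quadratic space under the cup product. The crystalline classes form a Lagrangian plane $H^1_f(\Q_p,V_d)$. The Selmer group $H^1_f(\Q,V_d)$ consists of the global classes which are crystalline at $p$. We write $r(d)$ for its dimension.

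\subsection{Orientations}\label{sOr}
Let $H$ be free of rank $4$ over a ring with involution $*$, with a perfect hermitian form $\{\,,\}$. Let $a_1,a_2$ be a basis of an isotropic direct summand $A$, and $g=a_1\wedge a_2$. Choose $a_1',a_2'$ with $\{a_i',a_{i'}\}=\delta_{ii'}$, and set
$$o(g):=a_1\wedge a_1'\wedge a_2\wedge a_2'.$$
This generator of $\wedge^4H$ depends only on $g$, and $o(fg)=(f/f^*)\,o(g)$ for a unit $f$. For a quadratic space over $L$ it depends only on $A$, and we write $o(A)$. It distinguishes the two families of Lagrangian planes:
\begin{equation}\label{eOr}
o(A)=(-1)^{\dim(A\cap B)}\,o(B).
\end{equation}

\section{The residual representation}
\begin{prop}\label{Pres}
For $p=3$, the semisimplified reduction of $V$ is $\one\oplus\one\oplus\omega\oplus\omega$.
\end{prop}
\begin{proof}
We use the argument of Serre and Ghitza \cite{Gh}. View $F$ as a ${\bf GSp}_4(\Z/4)$-invariant section of an automorphic bundle on the moduli scheme of level $4$ over $\cO$, scaled to be non-zero modulo $\varpi$. The Hecke correspondences at $\ell\nmid6$ are \'etale and preserve the finite set $\Sigma$ of superspecial points. So the lowest non-zero term in the expansion of $F$ modulo $\varpi$ along $\Sigma$ is an eigenvector with the same eigenvalues. It is still invariant under ${\bf GSp}_4(\Z/4)$.

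Let $\mathfrak o$ be a maximal order in the quaternion algebra ramified at $3$ and $\infty$. Let $G'$ be the similitude group of the standard hermitian form of rank two over this algebra, and $U\subset G'(\A_f)$ the stabilizer of $\mathfrak o^2$. By the description of $\Sigma$ in \cite{Gh}, our eigenvector is a function
$$f:G'(\Q)\backslash G'(\A_f)\to W,\qquad f(gu)=u_3^{-1}f(g)\quad(u\in U),$$
where $W$ is a finite-dimensional smooth representation of $U_3$ over $\overline\F_3$. Passing to a subquotient, we may assume that $W$ is irreducible. It then factors through the finite group ${\rm GU}_2(\F_3)$.

The group $\Gamma'=G'(\Q)\cap U$ consists of the monomial matrices with entries in $\mathfrak o^\times$, and has order $2\cdot12^2=288$. The mass of the genus is $(3-1)(3^2+1)/5760=1/288$ by \cite{HI}. Hence $G'(\A_f)=G'(\Q)U$, and $f(1)$ is a non-zero vector fixed by $\Gamma'$.

The image of $\Gamma'$ in ${\rm U}_2(\F_3)$ is the group of monomial matrices with entries in $\mu_4$. It contains the Sylow $2$-subgroup $Q$ of ${\rm SU}_2(\F_3)\cong{\rm SL}_2(\F_3)$. As $Q$ is normal in ${\rm GU}_2(\F_3)$, it acts trivially on $W$. So does the normal $3$-group ${\rm SU}_2(\F_3)/Q$. Since ${\rm SU}_2(\F_3)$ and the image of $\Gamma'$ generate ${\rm U}_2(\F_3)$, this group acts trivially too. Thus $W$ is a power of the similitude character, and $f$ is a multiple of a power of $\omega$ composed with the similitude.

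Therefore the Hecke polynomial of $F$ at each $\ell\nmid 6$ has roots $\ell^b,\ell^{b+1},\ell^{b+2},\ell^{b+3}$ modulo $\varpi$, with $b$ independent of $\ell$. We conclude by the theorems of Chebotarev and Brauer--Nesbitt.
\end{proof}

\section{Decomposition of the local cohomology}
Call $(d_+,d_-)$ \emph{admissible} if it lies in $\cD^+\times\cD^-$ or in $\{1\}\times\cD^0$. Then $\chi_{d_+}$ and $\chi_{d_-}$ have the same restriction $\chi$ to $G_{\Q_3}$. Let $G_d$ be the Galois group of the maximal extension of $\Q$ unramified outside $3d\infty$.

\begin{prop}\label{Pdec}
Let $(d_+,d_-)$ be admissible. Let $M$ be a finite $\cO[G_1]$-module whose simple subquotients are $\one$ or $\omega$, or a countable inverse limit of such modules. Then restriction is a quasi-isomorphism
$$R\Gamma(G_{d_+},M\otimes\chi_{d_+})\oplus R\Gamma(G_{d_-},M\otimes\chi_{d_-})\longrightarrow R\Gamma(\Q_3,M\otimes\chi).$$
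\end{prop}
\begin{proof}
It suffices to treat $M=\one$ and $M=\omega$ over $\F_3$. Let $d=d_\pm$ and $\xi\in\{\chi_d,\chi_d\omega\}$. The local cohomology of $\xi$ at each $\ell\mid d$ vanishes. The global Euler characteristic $h^1-h^0-h^2$ is $1$ if $\xi$ is odd and $0$ if $\xi$ is even. If $\xi$ is odd, the field it cuts out has class number prime to $3$. Hence, using Poitou--Tate duality for the second map,
\begin{equation}\label{eInj}
H^1(G_d,\xi)\hookrightarrow H^1(\Q_3,\xi),\qquad H^2(G_d,\xi\omega)\hookrightarrow H^2(\Q_3,\xi\omega).
\end{equation}

Suppose first that $d_\pm\equiv2\pmod3$. The local cohomology of $\chi$, and that of $\chi\omega$, is a line in degree one. By \eqref{eInj} and the Euler characteristic, the complex of the even character is acyclic, and that of the odd character maps isomorphically to the local one. Exactly one of $M\otimes\chi_{d_+}$ and $M\otimes\chi_{d_-}$ is odd, so the claim follows.

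Now let $d_+=1$ and $d=d_-\in\cD^0$. The group $H^1(G_1,\one)$ is the line given by the cubic subfield of $\Q(\mu_9)$, and $H^1(G_1,\omega)$ is spanned by the Kummer class of $3$. Both groups $H^2(G_1,\cdot)$ vanish, by the Euler characteristic.

By Kummer theory, $H^1(G_d,\chi_d\omega)$ is spanned by $\alpha/\bar\alpha=3^{h(d)}/\bar\alpha^2$. By the definition of $\cD^0$, this element and $3$ form a basis of $\Q_3^\times/\Q_3^{\times3}$. Also $H^2(G_d,\chi_d\omega)$ is a line, so it maps onto $H^2(\Q_3,\omega)$ by \eqref{eInj}. This settles $M=\omega$.

For $M=\one$, Poitou--Tate duality shows that $H^1(G_1,\one)$ and $H^1(G_d,\chi_d)$ map isomorphically onto the annihilators of $3$ and of $\alpha/\bar\alpha$. These are distinct lines in the plane $H^1(\Q_3,\one)$. All the groups $H^2$ vanish, and the groups $H^0$ match.
\end{proof}

By Proposition \ref{Pres}, this applies to a stable lattice in $V$. So $H^1(G_{d_\pm},V_{d_\pm})$ embeds in $H^1(\Q_3,V\otimes\chi)$; call the image $\cL(d_\pm)$. It is isotropic by global reciprocity, and
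\begin{equation}\label{eDec}
H^1(\Q_3,V\otimes\chi)=\cL(d_+)\oplus\cL(d_-),\qquad r(d_\pm)=\dim\bigl(\cL(d_\pm)\cap H^1_f(\Q_3,V\otimes\chi)\bigr).
\end{equation}
In particular both $\cL(d_\pm)$ are Lagrangian planes.

\section{Proof of the main theorems}
The following propositions are proved in \S\S7--9 and in \S10 respectively.

\begin{prop}\label{Pconv}
Let $p$ be an odd prime and $p\nmid d$. If $L(\frac12,F,\chi_d)=0$, then $H^1_f(\Q,V_d)\neq0$.
\end{prop}

\begin{prop}\label{Ppar}
For $p=3$, the integers $r(1)$ and $r(5)$ are even.
\end{prop}

\subsection{Proof of Theorem \ref{T2}}
Consider (i), and write $H^1_f$ for $H^1_f(\Q_3,V\otimes\chi)$. By \eqref{eDec} and \eqref{eOr}, all the planes $\cL(d)$ with $d\in\cD^+\cup\cD^-$ have the same orientation. Since $r(5)$ is even, it is also the orientation of $H^1_f$. Hence $r(d)\in\{0,2\}$ for all these $d$.

If $r(d_+)=2$ for one $d_+\in\cD^+$, then $H^1_f=\cL(d_+)$, and \eqref{eDec} gives $r(d_-)=0$ for every $d_-\in\cD^-$. So $r$ vanishes on all of $\cD^+$ or on all of $\cD^-$. Now apply Proposition \ref{Pconv}. Part (ii) follows in the same way from the pairs $(1,d)$ with $d\in\cD^0$. \qed

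\subsection{Proof of Theorem \ref{T1}}
Nakagawa and Horie \cite{NH} extended the Davenport--Heilbronn theorem to arithmetic progressions. In particular, the $3$-torsion of the class group has mean order $2$ over the negative fundamental discriminants $\equiv2\pmod 3$, and also over those $\equiv3\pmod9$. So in each progression the class number is prime to $3$ with lower density at least $\frac12$. The map $d\mapsto-3d$ identifies the positive $d\equiv2\pmod3$ with the second progression. Among the fundamental discriminants of a given sign, those $\equiv2\pmod3$ have density $\frac38$. Thus each of $\cD^\pm$ has lower density at least $\frac12\cdot\frac38\cdot\frac12=\frac3{32}$. \qed

\section{Two applications}
Since $\cD^\pm$ do not depend on $F$, we get simultaneous non-vanishing of infinitely many twists for many forms at once.

\begin{cor}
In any finite set of forms from $\bigcup_{k,j}\mathcal B_{k,j}$, either at least half of the forms satisfy $L(\frac12,F,\chi_d)\ne0$ for all $d\in\cD^+$, or at least half do so for all $d\in\cD^-$.
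\end{cor}

This is immediate from Theorem \ref{T2}(i). It applies, for example, to the forms of one weight whose Satake parameters lie in a given set, as in \cite{KT}.

\begin{cor}
For every $F\in\mathcal B_{k,j}$, the near equivalence class on $\Mp_4(\A)$ attached to $\Pi$ in \cite{GI} contains a globally generic cuspidal representation.
\end{cor}
\begin{proof}
By Theorem \ref{T2}(ii), $L(\frac12,\Pi\otimes\chi_d)\neq0$ for $d=1$ or $d=-8$. Then $\Pi\otimes\chi_d$ descends to a globally generic cuspidal representation of $\Mp_4(\A)$, relative to any additive character \cite{GRS}. Scaling the additive character by $d$ twists the parameter by $\chi_d$.
\end{proof}

\section{A cusp form on the metaplectic group}
In \S\S7--9 we assume that $p\nmid d$ and $L(\frac12,F,\chi_d)=0$.

We first choose an auxiliary form. The $(j+3)$-th power of the Hecke character of $y^2=x^3-x$ gives a newform of weight $j+4$, trivial character and $2$-power level. Twisting by $\chi_{-q}$, for a prime $q\equiv7\pmod8$, changes its root number. So by \cite{FH} it has a quadratic twist $\tau$, unramified at $p$, with $L(\frac12,\tau)\neq0$. The representation $V_\tau:=\rho(\tau|\cdot|^{1/2})$ is irreducible and induced from a character. Its Frobenius eigenvalues at every prime $\ell$ have absolute value $\ell^{-1/2}$. By Kato \cite[Theorem 14.2]{Ka},
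\begin{equation}\label{eKato}
H^1_f(\Q,V_\tau)=0.
\end{equation}
Let $N$ be the product of $4|d|$ and the conductor of $\tau$. Put $\phi:=(\Pi\otimes\chi_d)\boxplus\tau$. Its infinitesimal character is $\{\pm a_1,\pm a_2,\pm a_3\}$, where
$$a_1=\tfrac j2+k-\tfrac32\ >\ a_2=\tfrac{j+3}2\ >\ a_3=\tfrac{j+1}2.$$
Set $a_4:=-\frac12$ and $\kappa:=(a_1+1,a_2+2,a_3+3,a_4+4)$. Parameters and parabolic induction $\rtimes$ on metaplectic groups are taken relative to the character of $\A/\Q$ with archimedean component $e^{-2\pi ix}$.

\begin{lem}\label{Ltheta}
There is an irreducible genuine cuspidal representation $\tpi$ of $\Mp_8(\A)$, holomorphic of weight $\kappa$ and spherical outside $N$, such that for every prime $\ell$
$$\tpi_\ell\hookrightarrow|\cdot|^{-1/2}\rtimes\tpi^0_\ell,$$
where $\tpi^0_\ell$ is a tempered representation of $\Mp_6(\Q_\ell)$ with parameter $\phi_\ell$.
\end{lem}
\begin{proof}
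Let $\SO_7$ be the group of the pure Cayley octonions with the form $x\mapsto x^2$. This form is negative definite, has trivial discriminant, and is split at all primes.

At each prime, take the member of the packet of $\phi_\ell$ with trivial character. At infinity, take the representation of highest weight $\lambda=(a_1-\frac52,a_2-\frac32,a_3-\frac12)$. Its character has values $-,+,-$ on the summands indexed by $a_1,a_2,a_3$ (see \cite{CR}). Since $\tau$ accounts for the middle summand, this character is trivial on the global component group. By the multiplicity formula \cite{Ta}, the tensor product is an automorphic representation $\sigma$ of $\SO_7(\A)$.

Extend each $\sigma_v$ to ${\bf O}_7$ so that its theta lift to $\Mp_6$ is non-zero. At a prime $\ell$, the element $-1$ then acts by the root number of $\phi_\ell$, and the lift $\tpi_\ell^0$ is tempered with parameter $\phi_\ell$ \cite{GS}. At infinity, $-1$ acts by $(-1)^{\lambda_1+\lambda_2+\lambda_3}$ \cite{KV}, which is again the local root number. The product of these signs is the root number of $\phi$, which is $1$. So the extension is automorphic.

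Consider the global theta lifts of $\sigma$ to $\Mp_{2n}$. They vanish for $n\leq2$ because $\sigma$ is tempered. The lift for $n=3$ vanishes by the Rallis inner product formula \cite{Ya}, because $L(\frac12,\phi)=0$. For $n=4$ the local lifts are non-zero and $L(\frac32,\phi)\neq0$. By the non-vanishing criterion of \cite{GQT}, the global lift is non-zero and cuspidal.

Let $\tpi$ be an irreducible summand of it. It is holomorphic of weight $(\lambda,0)+\frac72=\kappa$ by \cite{KV}. By \cite[Theorem 4.3]{AG}, $\tpi_\ell$ is the Langlands quotient of $|\cdot|^{1/2}\rtimes\tpi_\ell^0$, which gives the embedding.
\end{proof}

\section{$p$-adic approximation}
Replace $N$ by a high power. Then the metaplectic cover splits over the principal congruence subgroup of level $N$, and $\tpi$ and all $\tpi^0_\ell$ have vectors of this level. On forms of level $\Gamma(N)\cap\Gamma_0(p^2)$, consider the commuting operators:
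\begin{itemize}
\item the spherical Hecke operators at $\ell\nmid Np$;
\item for $\ell\mid N$, the operator $U_\ell$ attached to ${\rm diag}(\ell,1,1,1,\ell^{-1},1,1,1)$;
\item the operator $U_p$ attached to ${\rm diag}(p1_4,p^{-1}1_4)$.
\end{itemize}
We use the adelic normalization, which does not depend on the weight. By Jacquet's lemma, the non-zero eigenvalues of $U_\ell$ and $U_p$ are read off from Jacquet modules. So after scaling by constants, such an eigenvalue of $U_\ell$ is $\eta(\ell)$, where the local representation embeds in some $\eta\rtimes\pi'$. Such an eigenvalue of $U_p$ on a spherical representation is $b_1b_2b_3b_4$, where $(b_1^{\pm1},\dots,b_4^{\pm1})$ is the Satake parameter.

By Lemma \ref{Ltheta}, $\tpi$ contains a holomorphic eigenform $G$ with
$$U_\ell G=\ell^{1/2}G,\qquad U_pG=b_1b_2b_3\,p^{1/2}G,\qquad |b_\nu|_\infty=1.$$
Let $t_\ell$ denote $\ell^{-1/2}$ times the trace of the Satake parameter at $\ell$.

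\begin{prop}\label{Papp}
There are positive integers $M_i\to\infty$, divisible by $p-1$ and tending to $0$ in $\Z_p$, and irreducible genuine cuspidal representations $\tpi_i$ of $\Mp_8(\A)$, holomorphic of weight $\kappa+M_i$ and spherical outside $N$, with the following properties. All limits are $p$-adic.
\begin{itemize}
\item[(i)] For $\ell\nmid Np$, $t_\ell(\tpi_i)\in L$ and $t_\ell(\tpi_i)\to t_\ell(\tpi)$.
\item[(ii)] For $\ell\mid N$, $\tpi_{i,\ell}$ embeds in some $\eta_i\rtimes\pi_i'$ with $\eta_i(\ell)\to\ell^{1/2}$.
\item[(iii)] The Satake parameter of $\tpi_{i,p}$ can be written as $(b_{i,\nu}^{\pm1})_{\nu\leq4}$ so that $\prod_\nu p^{M_i-1/2}b_{i,\nu}$ tends to a number $u$ with $|u|_\infty=p^{-3/2}$.
\end{itemize}
\end{prop}
\begin{proof}
We follow Coleman's method \cite{Cole}; in degree one, compare \cite{Ra}.

\emph{Step 1: the Banach space.} Let $Y$ be the minimal compactification over $\cO$ of the Siegel variety of degree $4$ and level $\Gamma(N)$. Choose $t$, divisible by $p-1$, such that the $t$-th power of the Hodge line bundle is very ample and has a section $E$ lifting a power of the Hasse invariant. For small rational $v>0$, let $Y(v)$ be the affinoid $|E|\geq p^{-v}$.

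Let $S_m$ be the space of cusp forms of weight $\kappa+tm$ on $\Gamma(N)$. Division by $\theta(Z)=\sum_{x\in\Z^4}e^{2\pi i\,{}^txZx}$ turns them into meromorphic forms of integral weight. This gives $S_m$ an $L$-structure, because holomorphy and cuspidality can be tested on the tensor square of a form. In this description a Hecke correspondence acts as in integral weight, up to a meromorphic factor whose eighth power is defined over $L$. As $L$ has only finitely many extensions of degree at most $8$, we may assume that all our operators are defined over $L$, and that $L$ contains every $\ell^{1/2}$.

Multiplication by $\theta$ embeds $\bigoplus_m S_m$ in a finitely generated module over the ring of scalar forms of weight divisible by $t$. Hence it defines a coherent sheaf on $Y_L$. Let $B$ be the Banach space of its sections on $Y(v)$. Since $Y(v)$ is a Weierstrass domain in the affine variety $E\neq0$, the increasing union of the spaces $E^{-m}S_m$ is dense in $B$. Cusp forms of weight $\kappa+tm$ on $\Gamma(N)\cap\Gamma_0(p^2)$ also embed in $B$, by means of the canonical subgroup and division by $E^m$.

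\emph{Step 2: the operators.} Let $T$ be one of our correspondences at a prime $\ell\neq p$, with projections $q_1,q_2$. Then
$$E^{-m}T(E^mf)={\rm Tr}_{q_1}(e_T^m\,q_2^*f),\qquad e_T=q_2^*E/q_1^*E.$$
Isogenies of degree prime to $p$ preserve the Hasse invariant. So $T$ preserves $Y(v)$, and $|e_T-1|\leq p^{v-1}$ over $Y(v)$.

For small $v$, division by the canonical subgroup of level $p^2$ defines a finite map $\Phi:Y(v/p^2)\to Y(v)$. It identifies $Y(v/p^2)$ with an open and closed part of the preimage of $Y(v)$ at level $\Gamma_0(p^2)$ (\cite[\S3.2]{Sc}). The operator $U_p$ is restriction to $Y(v/p^2)$ followed by the trace along $\Phi$, so it is compact on $B$. Moreover
$$E^{-m}\,p^{4tm}U_p(E^mf)=U_p(e_p^mf),$$
where $e_p$ is the quotient of $E$ by its normalized pull-back under $\Phi$. The Fourier expansion of $e_p$ is congruent to $1$, so $|e_p-1|\leq p^{-1}$ on the ordinary locus. By the maximum principle, $|e_p-1|\leq p^{-1/2}$ on $Y(v/p^2)$ once $v$ is small.

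Replacing $m$ by a variable $s$ in a small disc about $0$, we obtain analytic families $T(s)$ and $U_p(s)$ of operators on $B$. They commute, because they do at integers. Let $\TT$ be the polynomial algebra over $L$ on these countably many operators.

\emph{Step 3: classicality.} Fix $h$ at least the slope of $G$. After shrinking the disc, the projector $P(s)$ onto the part of $B$ of $U_p(s)$-slope at most $h$ is analytic in $s$ and of constant finite rank $n$ \cite{Cole}. By density there are $f_1,\dots,f_n$ in one space $E^{-m_0}S_{m_0}$ such that the $P(s)f_\nu$ form a basis of $P(s)B$ at $s=0$. The same then holds for all $s$ near $0$.

Let $m\geq m_0$ be an integer which is $p$-adically near $0$. The span of $E^{-m}S_m$ under $U_p(m)$ is a finite-dimensional space of classical forms. It is stable under $P(m)$ and contains the $f_\nu$, so it contains $P(m)B$. Thus every character of $\TT$ occurring in $P(m)B$ comes from a cuspidal representation of weight $\kappa+tm$ which is spherical at $p$.

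\emph{Step 4: the limit.} The character $x$ of $G$ occurs in $P(0)B$. Choose $T_0\in\TT$ separating $x$ from the other characters there. Take integers $m_i\to\infty$ tending to $0$ in $\Z_p$, and characters $x_i$ in $P(m_i)B$ with $x_i(T_0)\to x(T_0)$. Each $x_i$ takes values in an extension of degree at most $n$, so we may assume that all take values in $L$.

A diagonal subsequence converges pointwise to a character $x'$. Each $x'(T)$ is an eigenvalue of $T$ on $P(0)B$. So $x'$ occurs in $P(0)B$, and therefore $x'=x$. Take $M_i=tm_i$.
\end{proof}

\section{Construction of a Selmer class}
By \cite{GI} and \cite{Li}, $\tpi_i$ has a global Arthur parameter $\psi_i=\boxplus\,\mu\boxtimes S_b$, and its components lie in the local packets of $\psi_i$. In particular, by \cite{Li}, $\psi_i$ is unramified outside $N$ and has the Satake parameters and the infinitesimal character of $\tpi_i$. The latter is $\{\pm(a_\nu+M_i)\}_{\nu\leq4}$, which is regular. If all $b$ equal $1$, then each $\tpi_{i,\ell}$ is tempered with Langlands parameter $\psi_{i,\ell}$.

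Let $\rho_i$ be the sum of the $\rho(\mu|\cdot|^{c+1/2})$ over the summands of $\psi_i$ and over $c=\frac{1-b}2,\dots,\frac{b-1}2$. It has dimension $8$, is unramified outside $Np$, and is crystalline with weights $-\frac12\pm(a_\nu+M_i)$. Its traces lie in $L$. After enlarging $L$, we may assume that all the absolutely irreducible constituents of all the $\rho_i$ are defined over $L$.

By the Hermite--Minkowski theorem, the continuous homomorphisms $G_\Q\to\GL_n(\cO)$ unramified outside $Np$ form a compact set for uniform convergence. We pass to convergent subsequences without further comment. By Proposition \ref{Papp}(i), the semisimplification of the limit of $\rho_i$ is
$$\rho:=V_d\oplus V_\tau\oplus\one\oplus\e.$$
At every prime $\ell$, six of the Frobenius eigenvalues of $\rho$ have absolute value $\ell^{-1/2}$, and the other two are $1$ and $\ell^{-1}$. We refer to this as \emph{purity}.

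\begin{lem}\label{L1}
For large $i$, $\rho_i$ has no constituent of dimension one, and all $b$ in $\psi_i$ equal $1$.
\end{lem}
\begin{proof}
A character of $G_\Q$ of Hodge--Tate weight $h$ has Frobenius eigenvalues of absolute value $\ell^h$. For a constituent of $\rho_i$ we would have $|h|\geq M_i-1$. But the Satake parameters of $\psi_i$ have absolute values between $\ell^{-7/2}$ and $\ell^{7/2}$. This proves the first claim.

If some $b\geq2$, then $\rho_i$ contains $r_i\oplus(r_i\otimes\e)$ for some $r_i\neq0$. By purity the limit of $r_i$ can only be $\one$. So $r_i$ has dimension one, a contradiction.
\end{proof}

\begin{lem}\label{L2}
For $\ell\mid N$ and large $i$, the inertia group at $\ell$ has finite image under $\rho_i$, of order bounded independently of $i$.
\end{lem}
\begin{proof}
Finite subgroups of $\GL_8(L)$ have bounded order. So it suffices to show that the monodromy operator vanishes. Suppose it is non-zero for infinitely many $i$. Fix a Frobenius element corresponding to the uniformizer $\ell$. It has eigenvalues $\beta_i$ and $\beta_i/\ell$ on $\rho_i$, and purity forces $\beta_i\to1$. By self-duality $\beta_i^{-1}$ is also an eigenvalue. As $1$ is a simple eigenvalue in the limit, $\beta_i=\beta_i^{-1}$. Hence $\beta_i=1$ for large $i$.

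The local Langlands correspondence for $\Mp_8$ is compatible with cuspidal supports (\cite{GS}, \cite{Ku}, \cite{Mo}). So the character $\eta_i$ of Proposition \ref{Papp}(ii) occurs in the Weil group representation underlying $\psi_{i,\ell}$. Thus $\ell^{-1/2}\eta_i(\ell)$ is a Frobenius eigenvalue of $\rho_i$ tending to $1$, and it must equal $\beta_i=1$. Then $|\eta_i|_\infty=|\cdot|^{-1/2}$. This contradicts Casselman's criterion for the tempered representation $\tpi_{i,\ell}$.
\end{proof}

The next lemma is a form of Kisin's interpolation of crystalline periods \cite{Ki}.

\begin{lem}\label{L3}
Let $r_i:G_{\Q_p}\to\GL_n(\cO)$ be crystalline representations with Hodge--Tate weights bounded below, converging uniformly to $r$. Let $\gamma_i\in L$ be an eigenvalue of $\varphi$ on $D_{\rm cris}(r_i)$, and suppose $\gamma_i\to\gamma\neq0$. Then $D_{\rm cris}(r)^{\varphi=\gamma}\neq0$.
\end{lem}
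\begin{proof}
After a twist, all weights are non-negative. Then $D_{\rm rig}(r_i)^{\varphi=\gamma_i,\,\Gamma=1}\neq0$, where $D_{\rm rig}$ is the $(\varphi,\Gamma)$-module over the Robba ring. Consider the product of ${\mathbb G}_m$ with the rigid space of framed deformations of $r$ modulo $\varpi$. The points $(r_i,\gamma_i)$ converge to $(r,\gamma)$ in an affinoid of this space. By \cite[\S4.4]{KPX}, the $(\varphi,\Gamma)$-cohomology of the universal family, with $\varphi$ divided by the ${\mathbb G}_m$-coordinate, is computed by a perfect complex in degrees $[0,2]$, compatibly with base change. So the locus where $H^0\neq0$ is closed. Finally, $D_{\rm rig}(r)^{\Gamma}\subset D_{\rm cris}(r)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pconv}]
The characters $\e^{-M_i}$ tend to $\one$, and the weights of $\rho_i\otimes\e^{-M_i}$ are at least $-\frac12-a_1$. The four numbers $p^{M_i-1/2}b_{i,\nu}$ are eigenvalues of $\varphi$ on this twist, and they lie in a fixed finite extension. Their valuations are bounded below by weak admissibility, and their product tends to $u\neq0$. So we may assume that each has a non-zero limit.

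By Lemma \ref{L3}, the four limits are eigenvalues of $\varphi$ on $\rho$. Since $|u|_\infty=p^{-3/2}>p^{-2}$, purity shows that one of them is $1$. Let $\gamma_i\to1$ be the corresponding sequence.

Write $\rho_i=r_i\oplus r_i'$, where $r_i$ is the irreducible constituent whose limit contains $\one$. By Lemma \ref{L1}, $\dim r_i\geq2$. By Lemma \ref{L3} and purity, $\gamma_i$ does not occur in $r_i'\otimes\e^{-M_i}$ for large $i$. So it occurs in $r_i\otimes\e^{-M_i}$.

Choose $y\in\cO[G_\Q]$ acting by a scalar $c\neq0$ on $\one$ and by $0$ on the other constituents of $\rho$. For large $i$, $r_i(y)$ has a simple eigenvalue near $c$; let $v_i$ be an eigenvector. Realize $r_i$ on the lattice $\cO[G_\Q]v_i$ and pass to the limit. We get a representation $R$ over $L$, of dimension at least $2$, generated by a vector $v$ with $yv=cv$. Every simple quotient of $R$ is therefore $\one$, and $\one$ occurs in $R$ only once. Hence $R$ has a quotient which is a non-split extension
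\begin{equation}\label{eExt}
0\to W\to R_1\to\one\to0,
\end{equation}
with $W$ an irreducible constituent of $V_d\oplus V_\tau\oplus\e$.

By Lemma \ref{L3}, $D_{\rm cris}(R)^{\varphi=1}\neq0$. By purity the kernel of $R\to\one$ has no such period. So $D_{\rm cris}(R)$ maps onto $D_{\rm cris}(\one)$, and \eqref{eExt} is crystalline.

If $W=\e$, inertia at each $\ell\mid N$ acts on $R_1$ unipotently and, by Lemma \ref{L2}, with finite order. So it acts trivially. Then \eqref{eExt} lies in $H^1_f(\Q,L(1))=\Z^\times\otimes L=0$, which is impossible. The case $W=V_\tau$ is excluded by \eqref{eKato}. So $W$ is a direct summand of $V_d$, and \eqref{eExt} is a non-zero element of $H^1_f(\Q,V_d)$.
\end{proof}

\section{The parity of the Selmer rank}
We prove Proposition \ref{Ppar}. Let $p=3$ and $d\in\{1,5\}$, and write $V$ for $V_d$. Let $T\subset V$ be a stable lattice, maximal among those on which the pairing is integral. It is self-dual, since otherwise we could enlarge it by a stable line of $T^\vee/T$, using Proposition \ref{Pres}.

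\subsection{Iwasawa cohomology}
Write $\Gamma={\rm Gal}(\Q_3(\mu_{3^\infty})/\Q_3)=\{1,\sigma\}\times\Gamma_1$. Let $\gamma_n\in\Gamma$ satisfy $\e(\gamma_n)=1+3^n$, and let $\Gamma_n$ be the closed subgroup it generates. Put $\Lambda=\cO[[\Gamma_1]]=\cO[[X]]$ with $X=\gamma_1-1$, and let $*$ be the involution $\gamma\mapsto\gamma^{-1}$. Let $\cH$ be the ring of analytic functions on $|X|<1$. The variable in $(\varphi,\Gamma)$-modules is denoted by $\pi$.

We use the following facts from \cite{CC}, \cite{Colm} and \cite[\S\S3--4]{KPX}. The first Iwasawa cohomology of a $(\varphi,\Gamma)$-module $D$ is $\bH(D)=D^{\psi=1,\,\sigma=1}$. Elements of $\bH(T)$ are overconvergent, and $\bH(D_{\rm rig}(V))=\bH(T)\otimes_\Lambda\cH$. Tate duality gives a sesquilinear pairing $\{\,,\}$ which specializes to the cup product at $X=0$. The value $\{x,y\}$ is given by a formula involving only $(1-\varphi)x$, $(1-\varphi)y$, the action of $\Gamma$ and the residue.

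For a character $\delta$ of $\Q_3^\times$, let $e_\delta$ be the standard basis of the rank one module. Put $\delta^\vee=\e\delta^{-1}$ and $x_\delta=(1+\sigma)((1+\pi)e_\delta)$. In each of the following cases, the Iwasawa cohomology is concentrated in degree one, and $1-\varphi$ identifies it with the free module on $x_\delta$:
\begin{itemize}
\item over $\cH$, if $\delta(3)\notin3^\Z$;
\item over $\Lambda$ or $\F[[X]]$, if $\delta(3)=-1$;
\item over $\F((X))$, for every $\F$-valued $\delta$.
\end{itemize}
The element $c(\delta):=\{x_\delta,x_{\delta^\vee}\}$ depends only on $\delta|\Z_3^\times$, so it can be computed with $\delta(3)=-1$. It is therefore a unit of $\Lambda$ (or of $\F[[X]]$), and its image $c_\pm$ in $\F$ depends only on $\delta(-1)=\pm1$. The cup product is anticommutative and $\delta^\vee(-1)=-\delta(-1)$. Hence
\begin{equation}\label{eC}
c_-=-c_+.
\end{equation}

\subsection{The local generator}
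Let $D=D_{\rm rig}(V)$. A $\varphi$-stable symplectic flag in $D_{\rm cris}(V)$ gives a triangulation $D_1\subset\dots\subset D_4=D$ with $D_i^\perp=D_{4-i}$. Let $\delta_i$ be its characters and $h_i$ their Hodge--Tate weights. Then $\delta_{5-i}=\delta_i^\vee$ and $\delta_i(-1)=(-1)^{h_i}$. Also $\delta_i(3)\notin3^\Z$, by \S\ref{sGal}.

Choose a basis $e_i'\in D_i$ lifting $e_{\delta_i}$, with $\langle e_1',e_4'\rangle=\langle e_2',e_3'\rangle=1$. Choose $x_i\in\bH(D_i)$ such that $(1-\varphi)x_i$ lifts $x_{\delta_i}$. Then $o_{\rm loc}:=x_1\wedge x_2\wedge x_3\wedge x_4$ generates $\wedge^4\bH(D)$. At $X=0$, the vectors $x_1,x_2$ span the Lagrangian plane $H^1(D_2)$, and
\begin{equation}\label{eLoc}
o(H^1(D_2))=\bigl(c(\delta_1)^{-1}c(\delta_2)^{-1}o_{\rm loc}\bigr)\big|_{X=0}.
\end{equation}

\subsection{The global generator}
By Proposition \ref{Pdec}, the perfect complex $C=R\Gamma(G_d,T\otimes\Lambda)$ is a direct summand of the local Iwasawa complex. Over each of the rings $\Lambda[1/3]$ and $\Lambda_{(\varpi)}$, the local complex reduces to the hermitian module $\bH(T)$, free of rank $4$. There $H^1(C)$ is an isotropic direct summand of rank $2$.

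Let $g$ generate the free $\Lambda$-module $\det(C)^{-1}$, and put $o_{\rm gl}:=o(g)$ as in \S\ref{sOr}. It generates $\wedge^4\bH(T)$ over both rings, and specializes to $o(\cL(d))$ at $X=0$. Hence
\begin{equation}\label{eU}
o_{\rm loc}=w\,o_{\rm gl}\qquad\text{with }w\in\cH^\times.
\end{equation}

We compute $o_{\rm gl}$ modulo $\varpi$. Choose a stable symplectic flag $\overline T_1\subset\dots\subset\overline T_4=T/\varpi$, with characters $\eta_i\in\{\chi_d,\chi_d\omega\}$. Normalize the $e_{\eta_i}$ in the same way as the $e_{\delta_i}$. Let $a\in\{1,4\}$ and $b\in\{2,3\}$ be the indices at which $\eta_i$ is the odd character $\chi_d\omega$.

Over $\F((X))$, the global complex of $\eta_i$ is a direct summand of the local one. By the Euler characteristic, it is the whole of it if $\eta_i$ is odd, and is acyclic if $\eta_i$ is even. So we can choose $y_i\in\bH(\overline T_i)\otimes\F((X))$ with $(1-\varphi)y_i$ lifting $x_{\eta_i}$, and with $y_a,y_b$ global.

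Determinants are multiplicative, and each of the two characters occurs twice. So $g$ reduces to $f^2\,y_a\wedge y_b$ for some $f\in\F((X))^\times$, up to a unit of $\F[[X]]$. Note that $f/f^*$ has constant term $\pm1$. The matrix pairing $(y_a,y_b)$ with $(y_{5-a},y_{5-b})$ is triangular. By \eqref{eC}, for either value of $a$ the element $y_a\wedge y_{5-a}/\{y_{5-a},y_a\}$ equals $c_-^{-1}y_1\wedge y_4$, up to a factor in $1+X\F[[X]]$. The same holds for $b$. Therefore
\begin{equation}\label{eGl}
o_{\rm gl}\bmod\varpi\ \in\ c_+^{-2}\,(1+X\F[[X]])\;y_1\wedge y_2\wedge y_3\wedge y_4.
\end{equation}

\subsection{Comparison}
\begin{lem}\label{Lw}
The number $w(0)$ lies in $\cO^\times$ and reduces to $c_+^2$.
\end{lem}
\begin{proof}
Let $e_1,\dots,e_4$ be a basis of the overconvergent module of $T$ whose reduction is adapted to the flag and lifts the $e_{\eta_i}$. We normalize it so that $e_1\wedge\dots\wedge e_4$ is the volume element defined by the symplectic form. Then the matrix $A(\pi)$ expressing $(e_i')$ in terms of $(e_i)$ has determinant $1$.

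Put $\theta_n(z)=(1+\sigma)((1+\pi)\varphi^n(z))$. Then $D^{\psi=0,\sigma=1}=\bigoplus_{\gamma\in\Gamma_1/\Gamma_n}\gamma\,\theta_n(D)$, and
$$(\gamma_n-1)\theta_n(z)=\theta_n(Z_nz),\qquad Z_n:=\pi+(1+\pi)(\gamma_n-1).$$

Use the Gauss norm on the circle $|\pi|=s$ relative to the basis $(e_i)$. Modulo $\varpi$, the matrix of some $\gamma_{n_0}$ is congruent to $1$ modulo $\pi^3$. By overconvergence there is $s_0<1$ such that $\|\gamma_n-1\|_s\leq s^2$ for all $n\geq n_0$ and $s_0\leq s<1$. For fixed $s$ this norm tends to $0$ as $n\to\infty$. We may assume that the same estimates hold for the rank one modules of the $\delta_i$. We may also assume that $A^{\pm1}$, and the images under $1-\varphi$ of generators of $\bH(T)$, converge on $s_0\leq|\pi|<1$.

For a Laurent series $f$ convergent on the circle, these estimates give
\begin{equation}\label{eApp}
\|f(Z_n)-f(\pi)\|_s\leq s^{-1}\|\gamma_n-1\|_s\,|f|_s\leq s\,|f|_s.
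\end{equation}
So $(f_i)\mapsto\sum f_i(Z_n)e_i$ is an isometric isomorphism on each circle. Thus the $\theta_n(e_i)$ form a basis over the functions on the annulus $\mathcal A_n=\{X\mid s_0\leq|\gamma_n-1|<1\}$. The same argument on the graded pieces of the triangulation shows that the $\theta_n(e_i')$ also form a basis on the whole of $\mathcal A_n$.

Let $\det_n$ be the $\cH$-linear map on $\wedge^4\bH(D)$ which applies $1-\varphi$ and takes the determinant in the basis $\theta_n(e_i)$. We have $\theta_n(e_\delta)=\delta(3)^nx_\delta$ and $\prod\delta_i(3)=1$. So $\det_n(o_{\rm loc})$ is the determinant of the change of basis from $\theta_n(e_i)$ to $\theta_n(e_i')$. In particular it has no zero on $\mathcal A_n$.

On the circle $s=s_0$, \eqref{eApp} shows that this change of basis differs from $A(\gamma_n-1)$ by a matrix tending to $0$ with $n$. Fix $n$ so large that $|\det_n(o_{\rm loc})-1|<1$ on that circle. A function without zeros on an annulus has the same dominant monomial on every circle. So this inequality holds on all of $\mathcal A_n$.

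On the other hand, $\det_n(o_{\rm gl})$ is an overconvergent Laurent series with coefficients in $\cO$. Since $\prod\eta_i(3)=1$, its reduction lies in $c_+^{-2}(1+X\F[[X]])$ by \eqref{eGl}. So on circles near $|X|=1$ it is at distance less than $1$ from a lift of $c_+^{-2}$. Finally $|w/w(0)-1|<1$ on the open disc, because $w$ is a unit of $\cH$. The lemma follows by applying $\det_n$ to \eqref{eU} on such a circle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Ppar}]
The ratio of $o(H^1(D_2))$ to $o(\cL(d))$ is $\pm1$. By \eqref{eC}, \eqref{eLoc}, \eqref{eU} and Lemma \ref{Lw}, it is congruent to $\delta_1(-1)\delta_2(-1)$ modulo $\varpi$. So it equals $(-1)^{h_1+h_2}$.

Since $1$ is not an eigenvalue of $\varphi$, the Bloch--Kato exponential identifies $H^1_f$ with $D_{\rm dR}/{\rm Fil}^0$ for each of $D_2$, $D$ and $D/D_2$. Hence $H^1_f(\Q_3,V)\cap H^1(D_2)=H^1_f(D_2)$. Its dimension is the number $\nu$ of negative integers among $h_1,h_2$. By \eqref{eOr} and \eqref{eDec},
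$$r(d)\equiv h_1+h_2+\nu\pmod2.$$
One of $h_1,h_2$ lies in each of the pairs $\{h,-1-h\}$ with $h=\frac j2$ and $h=\frac j2+k-2$. Either member of a pair contributes $h$ modulo $2$ to the right-hand side. So $r(d)\equiv j+k-2\equiv0\pmod 2$.
\end{proof}

\end{document}
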